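\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\boB}{\mathcal{B}}
\newcommand{\boC}{\mathcal{C}}
\newcommand{\boE}{\mathcal{E}}
\newcommand{\boJ}{\mathcal{J}}
\newcommand{\boM}{\mathcal{M}}
\newcommand{\boX}{\mathcal{X}}
\newcommand{\lo}{\underline{g}}
\newcommand{\up}{\overline{g}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{On the soliton resolution in the energy space for leftons of the $b$-family of equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove soliton resolution for the non-integrable $b$-family of equations, for every $b \leq -5$. If the initial momentum density is nonnegative and has finite energy, then the solution converges strongly, as time tends to infinity, to a sum of leftons whose mutual distances diverge. The leftons carry all the momentum. No assumption is made on the size, the symmetry or the rate of decay of the datum. For these values of $b$, this confirms the behaviour observed numerically by Holm and Staley. The proof combines monotonicity formulae for the localized momentum with a Liouville type theorem, both valid for large solutions.
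\end{abstract}

\section{Introduction}

The subject of this paper is the $b$-family of equations
\begin{equation}
\label{bF}\tag{bF}
\partial_t m + u\, \partial_x m + b\, m\, \partial_x u = 0, \qquad m = u - \partial_{xx} u,
\end{equation}
for a velocity $u : \R \times \R \to \R$ and its momentum density $m$. This family was studied by Degasperis, Holm and Hone \cite{DHH}, and by Holm and Staley \cite{HS1, HS2} as a model for the competition between convection and stretching in a one-dimensional fluid. It contains the Camassa--Holm equation ($b = 2$) and the Degasperis--Procesi equation ($b = 3$), and no other member passes the integrability tests (see \cite{DHH, MN}). We are concerned with the regime $b < -1$, and we write $p := -b$.

For $m \geq 0$, set $\psi := m^{1/(2p)}$. The flow conserves the two quantities
$$M(m) := \int_\R m \quad {\rm and} \quad E(m) := \int_\R \Big( (\partial_x \psi)^2 + \frac{\psi^2}{4} \Big).$$
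We call $M$ the momentum and $E$ the energy. Up to a constant factor, $E$ is one of the Casimir functionals found in \cite{DHH}. The corresponding energy space is
$$\boX(\R) := \big\{ m : \R \to \R_+ \ {\rm s.t.} \ m^{1/(2p)} \in H^1(\R) \big\}.$$
It contains Gaussians as well as compactly supported densities.

The solitons of this regime, called leftons, are stationary. They are given by $(u, m) = (A U, A Q)(\cdot - a)$, with $A > 0$, $a \in \R$ and
\begin{equation}
\label{lefton}
U(x) := \cosh(\nu x)^{-1/\nu}, \qquad Q := U - U'' = \frac{p + 1}{2}\, U^p, \qquad \nu := \frac{p - 1}{2}.
\end{equation}
Notice that $M(AQ) = A M(Q)$ and $E(AQ) = A^{1/p} E(Q)$.

In the simulations of \cite{HS1, HS2}, a localized pulse breaks into a train of peakons when $b > 1$, and into a train of leftons when $b < -1$. The second observation is the soliton resolution conjecture for \eqref{bF} in the lefton regime. Our goal is to prove it for $b \leq -5$ (see Theorem~\ref{thm:main} below).

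Hone and Lafortune proved in \cite{HL} the orbital stability of a lefton in an exponentially weighted space. Charalampidis, Parker, Kevrekidis and Lafortune examined the stability of the solitons of \eqref{bF} numerically in \cite{CPKL}. Wu, Liu and Wang recently established in \cite{WLW} the asymptotic stability of one lefton, for any $b < -1$. As far as we know, the long-time behaviour for $b < -1$ has only been described for data close to a single lefton. In the peakon regime, Eckhardt and Teschl obtained in \cite{ET} the resolution for the Camassa--Holm equation by inverse spectral theory, a tool which is not available here. Molinet proved in \cite{Mol} a Liouville type theorem for $b \geq 1$ by following the momentum along the characteristics.

We describe below the variables used in the proofs, and then state the results.

\subsection{The Lagrangian framework}

We set $w := \psi^2 = m^{1/p}$ and
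$$\alpha(x) := \int_{-\infty}^x e^{z - x} m(z) \, dz = u - \partial_x u, \qquad \beta(x) := \int_x^{+\infty} e^{x - z} m(z) \, dz = u + \partial_x u.$$
The characteristics are the curves $t \mapsto q(t, y)$, where $\partial_t q = u(t, q)$ and $q(0, y) = y$. A dot denotes the time derivative along these curves. Equation \eqref{bF} then reads $\dot{w} = w\, \partial_x u$, that is
\begin{equation}
\label{lag}
w(t, q(t, y)) = w(0, y) \, \partial_y q(t, y).
\end{equation}
In particular, the zeros of $m$ are transported. Given a connected component $I$ of the set $\{ m(0, \cdot) > 0 \}$, we write $I(t) := q(t, I)$.

We localize the momentum and the energy by setting
$$\boM(t, x) := \int_{-\infty}^x m, \qquad \boE(t, x) := \int_{-\infty}^x \Big( (\partial_x \psi)^2 + \frac{\psi^2}{4} \Big),$$
and
\begin{equation}
\label{Epm}
\boE_\pm(t, x) := \int_{-\infty}^x \Big( \partial_x \psi \pm \frac{\psi}{2} \Big)^2 = \boE(t, x) \pm \frac{w(t, x)}{2}.
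\end{equation}
All these functions are extended by continuity to $x = \pm \infty$, and these two points are regarded as characteristics. Finally, if $m(t, x)$ solves \eqref{bF}, then so do its translates, $m(-t, -x)$, and $\mu\, m(\mu t, x)$ for $\mu > 0$.

\subsection{Soliton resolution in the original framework}

The Cauchy problem is globally well-posed in $\boX(\R)$ (see Proposition~\ref{prop:cauchy}). Our main result describes all its solutions.

\begin{thm}
\label{thm:main}
Let $b \leq -5$, and let $m$ be the solution to \eqref{bF} with initial datum $m^0 \in \boX(\R) \setminus \{ 0 \}$. There exist a nonempty, finite or countable set $\boJ$, amplitudes $A_j > 0$ and functions $a_j \in \boC^1(\R_+, \R)$, for $j \in \boJ$, such that
\begin{equation}
\label{conv:main}
\Big\| m(t, \cdot) - \sum_{j \in \boJ} A_j\, Q(\cdot - a_j(t)) \Big\|_{L^1(\R) \cap H^1(\R)} \to 0,
\end{equation}
and
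$$a_j'(t) \to 0, \qquad |a_i(t) - a_j(t)| \to + \infty \quad (i \neq j),$$
as $t \to + \infty$. The amplitudes satisfy
\begin{equation}
\label{sums}
M(Q) \sum_{j \in \boJ} A_j = M(m^0) \quad {\rm and} \quad E(Q) \sum_{j \in \boJ} A_j^{1/p} \leq E(m^0).
\end{equation}
\end{thm}

In terms of the velocity, \eqref{conv:main} gives $u(t, \cdot) - \sum_j A_j U(\cdot - a_j(t)) \to 0$ in $H^3(\R)$. The part of the energy which is not carried by the leftons is invisible in these norms.

\begin{remark}
$(i)$ Theorem~\ref{thm:main} contains the asymptotic stability of leftons in the unweighted energy space. Indeed, \eqref{sums} gives
$$\max_j A_j^{1 - 1/p} \geq \frac{M(m^0) E(Q)}{M(Q) E(m^0)}.$$
Hence, if $(m^0)^{1/(2p)}$ is $\eps$-close to $(AQ)^{1/(2p)}$ in $H^1(\R)$, one amplitude equals $A + O(\eps)$ and the sum of the others is $O(\eps)$.

$(ii)$ We do not prove the resolution for $-5 < b < -1$. The condition $p \geq 5$ is used in Subsection~\ref{sub:liouville} and in Lemma~\ref{lem:key}. We also do not claim that the amplitudes are distinct, nor that the positions $a_j(t)$ converge.
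\end{remark}

\subsection{Soliton resolution in the Lagrangian framework}

Theorem~\ref{thm:main} is deduced from a more precise statement, in which each component of the set $\{ m > 0 \}$ is followed separately.

\begin{thm}
\label{thm:comp}
Let $b$ and $m$ be as in Theorem~\ref{thm:main}, and let $I$ be a connected component of $\{ m^0 > 0 \}$. There exist a possibly empty, finite or infinite sequence $A_1 \geq A_2 \geq \ldots > 0$, and functions $a_j \in \boC^1(\R_+, \R)$, with $a_j(t) \in I(t)$ for $t$ large, such that
\begin{equation}
\label{conv:loc}
\psi(t, \cdot + a_j(t)) \to (A_j Q)^{1/(2p)} \quad {\rm in} \ H^1_{\rm loc}(\R),
\end{equation}
as well as
\begin{equation}
\label{conv:par}
a_j'(t) \to 0, \qquad a_{j + 1}(t) - a_j(t) \to + \infty, \qquad \int_{I(t)} m(t, \cdot) \to M(Q) \sum_j A_j,
\end{equation}
as $t \to + \infty$.
\end{thm}

In particular, when $m^0$ does not vanish, the leftons end up ordered by amplitude, with the largest one on the left.

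The scheme of the proof comes from the work of Bahri \cite{Bahri} on multi-solitons of the Landau--Lifshitz equation, which builds on those of Martel and Merle \cite{MM}, Martel, Merle and Tsai \cite{MMT}, and B\'ethuel, Gravejat and Smets \cite{BGS}. In this scheme, the monotonicity of a localized momentum controls the solution between the solitons and forces its weak limits to be localized. A Liouville type theorem then identifies these limits.

In those papers, as in \cite{WLW}, both steps rely on orbital stability. Two changes allow us to treat arbitrary data. First, we do not localize around modulated solitons. We optimize over the localization point instead, and show that
$$t \mapsto \max_{x \in \overline{I(t)}} \big( \boM - \lambda \boE_+ \big)(t, x)$$
is nondecreasing for every $\lambda > 0$, with no error term. Second, we prove the Liouville type theorem without linearizing, by a barrier and a contraction argument in which $\boM$ is the space variable.

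\subsection{Plan of the paper}

Section~\ref{sec:cauchy} deals with the Cauchy problem and the local conservation laws. In Section~\ref{sec:around}, we state the estimate provided by the monotonicity formulae, derive from it the two theorems above, and prove the Liouville type theorem. Section~\ref{sec:between} contains the monotonicity formulae and the proof of this estimate.

\section{The Cauchy problem in the Lagrangian framework}
\label{sec:cauchy}

By a solution to \eqref{bF}, we mean a continuous function $m \geq 0$ on $\R^2$, with $\psi \in L^\infty_{\rm loc}(\R, H^1(\R))$, which satisfies the equation in the sense of distributions with $u = \frac{1}{2} e^{-|\cdot|} * m$. We construct solutions by solving an ordinary differential equation for $q$, following the classical method of Ebin and Marsden \cite{EM}.

\begin{prop}
\label{prop:cauchy}
Let $p > 1$.\\
$(i)$ For any $m^0 \in \boX(\R)$, there is a unique solution with initial datum $m^0$. It conserves $M$ and $E$, and satisfies \eqref{lag} and
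\begin{equation}
\label{flux}
\dot{\boM} = \frac{p + 1}{2}\, \alpha \beta, \qquad \dot{\boE} = \frac{u w}{2} - \frac{w^{p + 1}}{2 (p + 1)}.
\end{equation}
The functions $w$, $\alpha$, $\beta$, $\dot{w}$, $\dot{\alpha}$ and $\dot{\beta}$ are bounded on $\R^2$ in terms of $p$ and $E$.\\
$(ii)$ Let $m_n$ and $m$ be solutions such that $\psi_n(0, \cdot) \rightharpoonup \psi(0, \cdot)$ in $H^1(\R)$. Then $\psi_n(t, \cdot) \rightharpoonup \psi(t, \cdot)$ in $H^1(\R)$ for any $t \in \R$, and $(\psi_n, \alpha_n, \beta_n, q_n) \to (\psi, \alpha, \beta, q)$ locally uniformly on $\R^2$.
\end{prop}

\begin{proof}
For any solution, $u$ and $\partial_x u$ are continuous, and bounded on bounded time intervals. Integration along the characteristics gives \eqref{lag}, so that
\begin{equation}
\label{ode}
\partial_t q(t, y) = \frac{1}{2} \int_\R e^{-|q(t, y) - q(t, z)|}\, m^0(z)\, \partial_y q(t, z)^{p + 1} \, dz.
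\end{equation}
The $y$-derivative of the right-hand side is obtained by inserting the factor ${\rm sgn}(z - y)\, \partial_y q(t, y)$ in the integral. Since $m^0 \in L^1(\R)$, \eqref{ode} is an equation with a locally Lipschitz vector field on the set of maps $q \in {\rm Id} + \boC^1_b(\R)$ such that $\inf \partial_y q > 0$. This gives uniqueness. It also gives a local solution $q$, from which we define $m$ by \eqref{lag}.

We have $\partial_t (m\, \partial_y q) = (p + 1)\, m\, \partial_x u\, \partial_y q$, where $m$ and $\partial_x u$ are evaluated at $(t, q)$. Since $\partial_x (\alpha \beta) = 2 m\, \partial_x u$, the first identity in \eqref{flux} and the conservation of $M$ follow. Therefore $|\partial_x u| \leq u \leq M/2$ and $|\ln \partial_y q| \leq M |t|/2$, and the solution is global.

The function $\partial_{xx} u = u - m$ is continuous, and bounded in $L^2 \cap L^\infty$ on bounded time intervals. Since $\ln \partial_y q = \int_0^t \partial_x u(s, q) \, ds$, the same holds for $\partial_{yy} q$. By \eqref{lag}, $\psi \in L^\infty_{\rm loc}(\R, H^1(\R))$, and along almost every characteristic,
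$$\dot{\psi} = \frac{1}{2} \psi\, \partial_x u, \qquad (\partial_x \psi)^{\cdot} = \frac{1}{2} \psi\, \partial_{xx} u - \frac{1}{2} \partial_x \psi\, \partial_x u.$$
The energy density $e := (\partial_x \psi)^2 + \psi^2/4$ thus satisfies
$$\dot{e} + e\, \partial_x u = (u - m)\, \psi\, \partial_x \psi + \frac{w}{2}\, \partial_x u = \partial_x \Big( \frac{u w}{2} - \frac{w^{p + 1}}{2 (p + 1)} \Big).$$
This gives the second identity in \eqref{flux} and the conservation of $E$, which controls $\| w \|_{L^\infty}$ and $M$. Writing $\alpha$ and $\beta$ as in \eqref{ode}, we get $|\dot{\alpha}| + |\dot{\beta}| \leq (p + 3) \| u \|_{L^\infty} (\alpha + \beta)$.

In $(ii)$, $\psi_n$ is bounded in $L^\infty(\R, H^1(\R))$ and $\partial_t \psi_n$ is bounded in $L^\infty(\R, L^2(\R))$. By the Arzel\`a--Ascoli theorem, any subsequence of $(\psi_n)$ has a further subsequence which converges locally uniformly. Then $\alpha_n$, $\beta_n$ and $q_n$ converge as well. The limit is a solution, so it is $\psi$ by uniqueness.
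\end{proof}

Combining \eqref{Epm} and \eqref{flux}, we obtain for any $\lambda > 0$ the two identities on which the paper rests:
\begin{align}
\label{mono+}
(\boM - \lambda \boE_+)^{\cdot} & = \frac{\beta}{2} \big( (p + 1) \alpha - \lambda w \big) + \frac{\lambda w^{p + 1}}{2 (p + 1)},\\
\label{mono-}
(\boM - \lambda \boE_-)^{\cdot} & = \frac{\alpha}{2} \big( (p + 1) \beta - \lambda w \big) + \frac{\lambda w^{p + 1}}{2 (p + 1)}.
\end{align}
Since $\partial_x \beta = \beta - m$, we also have
\begin{equation}
\label{Pi}
\dot{\boE}_+ = \frac{w}{2}\, \partial_x \Pi, \quad {\rm where} \quad \Pi := \frac{p}{p + 1} \boM + \beta.
\end{equation}

We close this section with some inequalities at fixed time. In the next lemma, constants depend only on $p$, $E$, $\lambda$ and their subscript.

\begin{lem}
\label{lem:elem}
Let $m \in \boX(\R)$ and $- \infty \leq x' \leq x'' \leq + \infty$, and write $[f] := f(x'') - f(x')$.\\
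$(i)$ We have
$$|[w]| \leq 2 [\boE] \quad {\rm and} \quad [\boM] \leq 4 [\boE] \big( \min \{ w(x'), w(x'') \} + 2 [\boE] \big)^{p - 1}.$$
Moreover, $\int_S m \leq 4 E \sup_S w^{p - 1}$ for any Borel set $S$.\\
$(ii)$ Assume that $x'$ is finite and that, for some $\eta \geq 0$,
$$\lambda \int_{x'}^x \Big( \partial_x \psi - \frac{\psi}{2} \Big)^2 \leq \eta + \int_{x'}^x m \quad {\rm for \ all} \ x \in [x', x''].$$
Then $w \leq C_R (w(x') + \eta)$ on $[x', x''] \cap [x', x' + R]$, for any $R > 0$.\\
$(iii)$ If $x'$ is finite, then
$$- C [\boE_+]^{1/2} \leq \Pi(x') - \frac{p}{p + 1} \boM(x'') \leq C [\boE_+]^{1/2} + m(x'') + \beta(x'').$$
\end{lem}

\begin{proof}
The first inequality in $(i)$ says that $\boE_\pm$ are nondecreasing. The others follow from $m = w^{p - 1} w$ and $w \leq 4 \partial_x \boE$.

For $(ii)$, the Duhamel formula and the Cauchy--Schwarz inequality give
$$w(x) \leq 2 e^{x - x'} \Big( w(x') + \int_{x'}^x \Big( \partial_x \psi - \frac{\psi}{2} \Big)^2 \Big) \leq C_R \Big( w(x') + \eta + \int_{x'}^x w \Big),$$
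and we apply the Gronwall lemma.

For $(iii)$, we multiply the identity $\partial_x m + p m = 2 p\, \psi^{2p - 1} (\partial_x \psi + \psi/2)$ by $1 - e^{x' - x}$, and integrate over $(x', x'')$. This yields
$$(p + 1) \int_{x'}^{x''} e^{x' - x} m \, dx - p [\boM] = (1 - e^{x' - x''})\, m(x'') + O \big( [\boE_+]^{1/2} \big).$$
The integral is equal to $\beta(x') - e^{x' - x''} \beta(x'')$, and $(iii)$ follows.
\end{proof}

\section{Convergence around the leftons}
\label{sec:around}

From now on, $p \geq 5$.

\subsection{Proofs of Theorems \ref{thm:comp} and \ref{thm:main}}

We fix a solution $m$ and a component $I$, and denote by $\overline{I(t)}$ the closure of $I(t)$ in $[- \infty, + \infty]$. Its two ends are characteristics on which $w = 0$. By \eqref{flux}, $\boE$ takes constant values $e_L < e_R$ on them, while $\boM$ is nondecreasing and tends to limits $\mu_L \leq \mu_R$ as $t \to + \infty$.

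The next proposition, proved in Section~\ref{sec:between}, cuts $I(t)$ into blocks. In each block, the momentum and the energy become proportional wherever $w$ is small.

\begin{prop}
\label{prop:tube}
There exist a possibly empty, finite or infinite sequence $\lambda_1 > \lambda_2 > \ldots > 0$, numbers $\kappa_k \in \R$, numbers $\mu_L = \mu_0 < \mu_1 < \ldots$ with $\sup_k \mu_k = \mu_R$, and continuous curves $X_0(t) < X_1(t) < \ldots$ in $\overline{I(t)}$, with the following properties. As $t \to + \infty$,
\begin{equation}
\label{gap}
w(t, X_k(t)) \to 0 \quad {\it and} \quad \boM(t, X_k(t)) \to \mu_k.
\end{equation}
Moreover, for each $k \geq 1$,
\begin{equation}
\label{tube}
\big| \boM - \lambda_k \boE - \kappa_k \big| \leq \frac{\lambda_k}{2}\, w + o(1),
\end{equation}
uniformly on $J_k(t) := [X_{k - 1}(t), X_k(t)]$.
\end{prop}

The limit profiles in a block are identified by the following Liouville type theorem.

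\begin{thm}
\label{thm:liouville}
Let $m \not\equiv 0$ be a solution to \eqref{bF}. Assume that there is $\lambda > 0$ such that
\begin{equation}
\label{tails}
\lambda \int_{-\infty}^x \Big( \partial_x \psi - \frac{\psi}{2} \Big)^2 \leq \int_{-\infty}^x m \quad {\it and} \quad \lambda \int_x^{+\infty} \Big( \partial_x \psi + \frac{\psi}{2} \Big)^2 \leq \int_x^{+\infty} m,
\end{equation}
for all $(t, x) \in \R^2$. Then $m(t, x) = A Q(x - a)$ for some $A > 0$ and $a \in \R$.
\end{thm}

Assuming these two statements, we can describe the limit profiles. Let $B_k > 0$ be the amplitude determined by $M(B_k Q) = \lambda_k E(B_k Q)$. It is an increasing function of $\lambda_k$.

\begin{lem}
\label{lem:profile}
Let $t_n \to + \infty$ and $z_n \in J_k(t_n)$ be such that $\inf_n w(t_n, z_n) > 0$. Then the distance from $z_n$ to the ends of $J_k(t_n)$ tends to $+ \infty$. Up to a subsequence, there is $a \in \R$ such that
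$$\psi(t_n, \cdot + z_n) \to (B_k Q)^{1/(2p)}(\cdot - a) \quad {\it in} \ H^1_{\rm loc}(\R).$$
\end{lem}

\begin{proof}
Set $\lambda := \lambda_k$ and $m_n(t, x) := m(t_n + t, z_n + x)$. Up to a subsequence, $m_n$ converges to a solution $m^* \not\equiv 0$ in the sense of Proposition~\ref{prop:cauchy}$(ii)$.

Fix $t \in \R$. Between the times $t_n$ and $t_n + t$, $w$ is bounded from below on the characteristic through $(t_n, z_n)$. By \eqref{gap}, this characteristic remains in $J_k$ for $n$ large. It also remains at a bounded distance from $z_n$. By \eqref{gap} and \eqref{tube},
$$\lambda \int_{X_{k - 1}}^x \Big( \partial_x \psi - \frac{\psi}{2} \Big)^2 \leq \int_{X_{k - 1}}^x m + o(1) \quad {\rm and} \quad \lambda \int_x^{X_k} \Big( \partial_x \psi + \frac{\psi}{2} \Big)^2 \leq \int_x^{X_k} m + o(1),$$
uniformly for $x \in J_k$. Lemma~\ref{lem:elem}$(ii)$ and its reflected version show that $w$ tends to $0$ at the points of $J_k$ lying at a bounded distance from its ends. Hence the intervals $J_k(t_n + t) - z_n$ exhaust $\R$.

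We may therefore apply \eqref{tube} at any two points $x' < x$. This gives, at time $t$,
$$\lambda \int_{x'}^x \Big( \partial_x \psi_n - \frac{\psi_n}{2} \Big)^2 \leq \int_{x'}^x m_n + \lambda w_n(t, x') + o(1).$$
Letting $n \to + \infty$ and then $x' \to - \infty$, we obtain the first inequality in \eqref{tails} for $m^*$. The second one is obtained in the same way. By Theorem~\ref{thm:liouville}, $m^* = A Q(\cdot - a)$.

We now prove that the convergence is strong. For $y_1 < y_2$, set
$$D_n(t) := \Big[ \boE_n(t, q_n(t, y)) - \boE^*(t, q^*(t, y)) \Big]_{y = y_1}^{y = y_2}.$$
The flux of energy in \eqref{flux} converges locally uniformly, so that $D_n(t) - D_n(0) \to 0$ for any $t$. By \eqref{tube},
$$\limsup_{n \to + \infty} D_n(t) \leq \frac{1}{\lambda} \int_{q^*(t, y_1)}^{q^*(t, y_2)} m^* + \frac{1}{2} \sum_{i = 1, 2} w^*(q^*(t, y_i)).$$
The right-hand side tends to $0$ as $t \to + \infty$, since the characteristics of a lefton tend to $+ \infty$. Thus $\limsup_n D_n(0) \leq 0$, and $\psi_n(0, \cdot) \to \psi^*$ in $H^1(y_1, y_2)$.

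Finally, we apply \eqref{tube} at the points $z_n \pm R$, and let $n$ and then $R$ tend to $+ \infty$. We get $M(m^*) = \lambda E(m^*)$, that is $A = B_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Fix $k \geq 1$ and a sequence $t_n \to + \infty$. Consider families of points $z_n^1 < \ldots < z_n^N$ in $J_k(t_n)$, defined along a subsequence, whose mutual distances diverge and such that
$$\psi(t_n, \cdot + z_n^i) \to (B_k Q)^{1/(2p)} \quad {\rm in} \ H^1_{\rm loc}(\R).$$
By Lemma~\ref{lem:profile} and \eqref{gap}, we have $N B_k M(Q) \leq \mu_k - \mu_{k - 1}$. We choose a family for which $N \geq 0$ is maximal. Using Lemma~\ref{lem:profile} again, we see that
$$\lim_{R \to + \infty} \limsup_{n \to + \infty} \, \sup \big\{ w(t_n, x) : x \in J_k(t_n), \ |x - z_n^i| \geq R \ {\rm for \ all} \ i \big\} = 0.$$
By Lemma~\ref{lem:elem}$(i)$, the momentum in this region vanishes in the same limit. Hence
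$$N B_k M(Q) = \mu_k - \mu_{k - 1},$$
so that $N =: N_k$ does not depend on the sequence $(t_n)$. Since $Q$ is even, we also have
$$\boM(t_n, z_n^i) \to s_{k, i} := \mu_{k - 1} + \Big( i - \frac{1}{2} \Big) B_k M(Q).$$

For $t$ large, define $a_{k, i}(t) \in I(t)$ by $\boM(t, a_{k, i}(t)) = s_{k, i}$. Since $Q$ is positive, $a_{k, i}(t_n) - z_n^i \to 0$. The sequence $(t_n)$ being arbitrary, \eqref{conv:loc} holds for $a_{k, i}$, with amplitude $B_k$. The function $\boM$ is of class $\boC^1$, with $\partial_x \boM = m$ and $\partial_t \boM = (p + 1) \alpha \beta/2 - u m$. Since $\partial_t \boM = 0$ for a lefton, $a_{k, i}$ is of class $\boC^1$ for $t$ large, and $a_{k, i}' \to 0$. We extend it to a $\boC^1$ function on $\R_+$.

It remains to list the pairs $(k, i)$ in lexicographic order. The distances between the curves $a_{k, i}$ diverge, by construction within a block and by Lemma~\ref{lem:profile} for different blocks. The last convergence in \eqref{conv:par} is the identity $\sum_k (\mu_k - \mu_{k - 1}) = \mu_R - \mu_L$.
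\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We gather the leftons given by Theorem~\ref{thm:comp} for all the components $I$. Two leftons from different components are separated by a zero of $\psi$, so their distance diverges by \eqref{conv:loc}. By Lemma~\ref{lem:elem}$(i)$, $\int_{I(t)} m \leq C (e_R - e_L)$, and this bound is summable over $I$. The equality in \eqref{sums} then follows from \eqref{conv:par} and dominated convergence. The inequality follows from \eqref{conv:loc}.

Given $\eps > 0$, we choose a finite set $\boJ_0 \subset \boJ$ and a number $R$ such that
$$\sum_{j \in \boJ_0} A_j \int_{-R}^R Q \geq M(m^0) - \eps \quad {\rm and} \quad \| Q \|_{L^1 \cap H^1(\{ |x| > R \})} \leq \eps.$$
Let $S(t)$ be the complement of the union of the intervals $[a_j(t) - R, a_j(t) + R]$, for $j \in \boJ_0$. For $t$ large, \eqref{conv:loc} shows that the difference in \eqref{conv:main} is $O(\eps)$ on these intervals, and that $\int_{S(t)} m \leq 2 \eps$. The sum of the leftons is $O(\eps)$ on $S(t)$. Since $\psi$ is uniformly H\"older continuous in space, $\sup_{S(t)} \psi \leq \omega(\eps)$ for $t$ large, where $\omega(\eps) \to 0$ as $\eps \to 0$. Therefore $\| m \|_{H^1(S(t))} \leq C \omega(\eps)^{2p - 1}$, which proves \eqref{conv:main}.
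\end{proof}

\subsection{Localization of the limit profile}

The first step towards Theorem~\ref{thm:liouville} is to show that the tails of the solution do not depend on time.

\begin{prop}
\label{prop:local}
Under the assumptions of Theorem~\ref{thm:liouville}, there exist $c_\pm > 0$ such that $0 < w(t, x) \leq c_\pm e^{\mp x}$ on $\R^2$, and
\begin{equation}
\label{asym}
w(t, x) = c_\pm e^{\mp x} \big( 1 + O(e^{-(p - 1) |x|}) \big) \quad {\it as} \ x \to \pm \infty,
\end{equation}
uniformly for $t \in \R$. Moreover, each characteristic runs from $- \infty$ to $+ \infty$.
\end{prop}

\begin{proof}
By symmetry, it is enough to consider the left tail. Fix $t$. By \eqref{tails} and Lemma~\ref{lem:elem}$(i)$, $\boE_- \leq C \boE^p$. In view of \eqref{Epm}, there is $\eps_0 \in (0, E)$, independent of $t$, such that $\boE \leq w \leq 2 \boE$ wherever $\boE \leq \eps_0$. In this region, $\partial_x \boE \geq \boE/4$. For $0 < \eps \leq \eps_0$, the interval $\{ \eps/2 \leq \boE \leq \eps \}$ thus has length at most $4 \ln 2$. By the Cauchy--Schwarz inequality,
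$$\int_{\{ \eps/2 \leq \boE \leq \eps \}} \big| \partial_x (\ln w - x) \big| = 2 \int_{\{ \eps/2 \leq \boE \leq \eps \}} \frac{|\partial_x \psi - \psi/2|}{\psi} \leq C \eps^\frac{p - 1}{2}.$$
Summing over dyadic values of $\eps$, we see that $\ln w - x$ has a finite limit $\ln c_-(t)$ at the left end of the set $\{ \boE > 0 \}$. Since $w$ tends to $0$ there, this end is $- \infty$. Moreover,
\begin{equation}
\label{rough}
\big| \ln w - x - \ln c_-(t) \big| \leq C \boE^\frac{p - 1}{2} \quad {\rm wherever} \ \boE \leq \eps_0.
\end{equation}

We next use the identity
\begin{equation}
\label{eta}
(\ln w - x)^{\cdot} = - \alpha.
\end{equation}
We integrate it over a bounded time interval along $q(\cdot, y)$, and let $y \to - \infty$. This shows that $c_-(t) = c_-$ is constant. By \eqref{rough}, $\boE \leq w \leq C e^x$ wherever $\boE \leq \eps_0$. This region therefore contains a fixed half-line, and $e^{-x} w \to c_-$ as $x \to - \infty$, uniformly in $t$.

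In particular, $m$ is bounded from below on a fixed interval, so that $u(t, x) \geq e^{-|x|}/C$ on $\R^2$. Hence each characteristic runs from $- \infty$ to $+ \infty$. By \eqref{lag} and \eqref{eta}, $0 < w \leq c_- e^x$ everywhere. Finally, along a characteristic parametrized by $x \leq 0$, the derivative of $\ln w - x$ is $- \alpha/u = O(e^{(p - 1) x})$. Integrating from $- \infty$ gives \eqref{asym}.
\end{proof}

\subsection{Proof of the Liouville type theorem}
\label{sub:liouville}

By scaling, we may assume that $M = 1$. For $s \in (0, 1)$, we define $X(t, s)$ by $\boM(t, X(t, s)) = s$. We have to prove that the oscillation
$$\delta := \sup_{t \in \R} X(t, s) - \inf_{t \in \R} X(t, s)$$
vanishes for all $s$. By Proposition~\ref{prop:local}, $\delta$ is a continuous function of $s$, which tends to $0$ at both ends of $(0, 1)$. Let $D$ be its maximum. Changing $m(t, x)$ into $m(-t, -x)$ if necessary, we may assume that $D$ is attained at some $s \leq 1/2$. After a translation, we may also assume that $c_-^p = p$.

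\medskip
\noindent{\it Step 1. The equation along the characteristics.}
We set
$$r := s^{1 - 1/p} \quad {\rm and} \quad g(t, r) := s^{1/p} e^{- X(t, s)}.$$
By Proposition~\ref{prop:local}, $1 - C r \leq g \leq 1$. Given a positive function $f$ of $r$, let $f_\sharp(r)$ be its harmonic mean over $(0, s)$ for the measure $\sigma^{1/p} d\sigma$, where $\sigma$ is the variable corresponding to $s$. The map $f \mapsto f_\sharp$ is nondecreasing and homogeneous of degree one. At the point $X = X(t, s)$, we have
$$\alpha = \int_0^s e^{X(t, \sigma) - X} d\sigma = \frac{p s}{p + 1} \frac{g}{g_\sharp}, \qquad \beta = \int_s^1 e^{X - X(t, \sigma)} d\sigma = \frac{p s^{1/p}}{(p - 1) g} \int_r^1 g.$$
Along each characteristic, $s$ increases from $0$ to $1$, and \eqref{flux} gives
$$\frac{dX}{ds} = \frac{1}{p + 1} \Big( \frac{1}{\alpha} + \frac{1}{\beta} \Big).$$
In the new variables, this becomes
\begin{equation}
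\label{eq:g}
- \frac{dg}{dr} = \frac{g_\sharp - g}{(p - 1) r} + \frac{g^2}{(p + 1) \int_r^1 g}.
\end{equation}
Here the derivative is taken along the characteristic, while $g_\sharp$ and the integral are computed at fixed time.

We introduce the envelopes $\lo := \inf_t g$ and $\up := \sup_t g$, so that $\delta = \ln (\up/\lo)$. They are also the envelopes of the family of all characteristics. By Proposition~\ref{prop:local}, $\lo$ is bounded from below on compact subsets of $(0, 1)$. By \eqref{eq:g}, this family is then uniformly Lipschitz on such subsets, and so are $\lo$ and $\up$. We integrate \eqref{eq:g} over $[r, r + h]$ along a characteristic which is almost extremal at $r + h$, and let $h \to 0$. For almost every $r$, we obtain
\begin{equation}
\label{env}
- \lo' \leq \frac{\up_\sharp - \lo}{(p - 1) r} + \frac{\lo^2}{(p + 1) \int_r^1 \lo}, \qquad - \up' \geq \frac{\lo_\sharp - \up}{(p - 1) r} + \frac{\up^2}{(p + 1) \int_r^1 \up}.
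\end{equation}

\medskip
\noindent{\it Step 2. A universal lower bound.}
We prove that
\begin{equation}
\label{barrier}
\lo(r) \geq (1 - r)^{1/3},
\end{equation}
by a sliding argument in the spirit of \cite{BN}. For $0 < \rho \leq 1$, set $h_\rho(r) := (1 - r/\rho)_+^{1/3}$. On $(0, \rho)$, we have $1 - h_\rho \leq - r h_\rho'$ by convexity, and $h_\rho^2 / \int_r^1 h_\rho = - 4 h_\rho'$. Since $\frac{1}{p - 1} + \frac{4}{p + 1} \leq 1$, we get
\begin{equation}
\label{sub}
- h_\rho' \geq \frac{1 - h_\rho}{(p - 1) r} + \frac{h_\rho^2}{(p + 1) \int_r^1 h_\rho} \quad {\rm on} \ (0, \rho).
\end{equation}
Because $\lo \geq 1 - C r$, the inequality $\lo \geq h_\rho$ holds for $\rho$ small. Let $\rho_0$ be the largest $\rho \leq 1$ for which it holds, and assume that $\rho_0 < 1$.

Recall that $\lo$ is positive on $(0, 1)$. For $\rho > \rho_0$ close enough to $\rho_0$, we therefore have $\lo \geq h_\rho$ on $[\rho_0, 1)$, and
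$$\int_r^1 \lo \geq \int_r^1 h_{\rho_0} + \int_{\rho_0}^1 \lo \geq \int_r^1 h_\rho \quad {\rm for \ all} \ r \leq \rho_0.$$
Set $d := (h_\rho - \lo)_+$. By \eqref{env}, \eqref{sub} and the bound $\up_\sharp \leq 1$, we have $d' \leq d/((p - 1) r)$ almost everywhere on $(0, \rho_0)$. Thus $r^{-1/(p - 1)} d$ is nonincreasing. It tends to $0$ as $r \to 0$, since $d = O(r)$. Hence $d = 0$ and $\lo \geq h_\rho$ on $(0, 1)$. This contradicts the definition of $\rho_0$, and \eqref{barrier} is proved.

\medskip
\noindent{\it Step 3. Contraction.}
Let $r_0 := 37/64$, so that $(1 - r_0)^{1/3} = 3/4$ and $r_0 > 2^{-4/5}$. Since $p \geq 5$, the maximum $D$ is attained at some $r \leq r_0$. Set $K := \sup_{0 < r \leq r_0} \delta(r)/r$, which is finite. By \eqref{env},
$$\delta' \leq \frac{1}{(p - 1) r} \Big( \frac{\up_\sharp}{\lo} - \frac{\lo_\sharp}{\up} \Big) + \frac{1}{p + 1} \Big( \frac{\lo}{\int_r^1 \lo} - \frac{\up}{\int_r^1 \up} \Big).$$
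For $r \leq r_0$, we have $\lo \geq e^{- K r} \up$ on $(0, r]$, and $\up \leq e^D \lo$ on $(0, 1)$. Using \eqref{barrier} and $\up \leq 1$, we bound the first bracket by
$$(1 - e^{- 2 K r})\, \frac{\up_\sharp}{\lo} \leq 2 K r (1 - r)^{-1/3},$$
and the second one by
$$(1 - e^{-D})\, \frac{\lo}{\int_r^1 \lo} \leq \frac{4 D}{3} (1 - r)^{-4/3}.$$
Therefore
$$\delta' \leq \frac{K}{2} (1 - r)^{-1/3} + \frac{2 D}{9} (1 - r)^{-4/3}.$$
The right-hand side is nondecreasing in $r$, so $\delta(r)/r$ is bounded by its mean value over $(0, r_0)$. This reads
$$\frac{37}{64} K \leq \frac{21}{64} K + \frac{2}{9} D.$$
Hence $K \leq 8 D/9$, and $D \leq K r_0 \leq 37 D/72$. We conclude that $D = 0$.

The solution is thus independent of time. Equation \eqref{bF} reduces to $u\, \partial_x w = w\, \partial_x u$, so that $u - \partial_{xx} u = c\, u^p$ for some $c > 0$. The positive solutions of this equation which vanish at infinity are the translates of one multiple of $U$. This completes the proof of Theorem~\ref{thm:liouville}. \qed

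\section{The momentum and the energy between the leftons}
\label{sec:between}

We return to the solution $m$ and the component $I$ of Proposition~\ref{prop:tube}. By \eqref{Epm}, inequality \eqref{tube} amounts to an upper bound on $\boM - \lambda_k \boE_+$ and a lower bound on $\boM - \lambda_k \boE_-$. Both rely on the following lemma, which gives a sign to \eqref{mono+} and \eqref{mono-} at the extremal points.

\begin{lem}
\label{lem:key}
Let $p \geq 5$, $\lambda > 0$ and $- \infty \leq x_1 < x_0 < + \infty$, and let $\psi \in H^1(x_1, x_0)$ be nonnegative. Assume that the function
$$\boB(x) := \int_x^{x_0} \Big( \psi^{2p} - \lambda \Big( \partial_x \psi + \frac{\psi}{2} \Big)^2 \Big)$$
is nonnegative on $(x_1, x_0)$, and that $\boB(x_1) \geq \lambda \psi(x_1)^2$. Then
$$\lambda \psi(x_0)^2 \leq (p + 1) \int_{x_1}^{x_0} e^{x - x_0} \psi(x)^{2p} \, dx.$$
\end{lem}

Its proof is postponed to Subsection~\ref{sub:key}.

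\subsection{Monotonicity and construction of the blocks}

For $\lambda > 0$, we set
$$G(t, \lambda) := \max_{x \in \overline{I(t)}} (\boM - \lambda \boE_+)(t, x).$$

\begin{prop}
\label{prop:mono}
The function $G(\cdot, \lambda)$ is nondecreasing. If $x_\lambda(t)$ is any point where the maximum is attained, then $w(t, x_\lambda(t)) \to 0$ as $t \to + \infty$.
\end{prop}

\begin{proof}
We claim that $\lambda w \leq (p + 1) \alpha$ at $x_\lambda(t)$. This is clear at the ends of $I(t)$, where $w = 0$. At an interior point, it follows from Lemma~\ref{lem:key}, with $x_0 = x_\lambda(t)$ and $x_1$ the left end of $I(t)$.

We now follow the characteristic through $(t, x_\lambda(t))$. By Proposition~\ref{prop:cauchy}, the right-hand side of \eqref{mono+} is uniformly Lipschitz along it. For any $h > 0$, we obtain
\begin{equation}
\label{stepG}
G(t + h, \lambda) \geq G(t, \lambda) + \frac{\lambda h}{2 (p + 1)}\, w(t, x_\lambda(t))^{p + 1} - C h^2.
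\end{equation}
Summing over finer and finer subdivisions of a time interval shows that $G(\cdot, \lambda)$ is nondecreasing. Being bounded by $M$, it converges. Then \eqref{stepG} gives $\limsup_{t \to + \infty} w(t, x_\lambda(t))^{p + 1} \leq C h$ for any $h > 0$.
\end{proof}

The limit $G_\infty(\lambda)$ of $G(t, \lambda)$ is a convex function of $\lambda$. The number $- \boE_+(t, x_\lambda(t))$ is a subgradient of $G(t, \cdot)$ at $\lambda$, so its accumulation points are subgradients of $G_\infty$. If $G_\infty$ is differentiable at $\lambda$, we deduce that
\begin{equation}
\label{vertex}
(\boE, \boM, w)(t, x_\lambda(t)) \to (e(\lambda), \mu(\lambda), 0),
\end{equation}
where $e(\lambda) := - G_\infty'(\lambda)$ and $\mu(\lambda) := G_\infty(\lambda) + \lambda e(\lambda)$.

Let $\lambda' > \lambda''$ be two points of differentiability such that $\Delta := e(\lambda'') - e(\lambda') > 0$. By the maximality of $x_{\lambda''}(t)$ and Lemma~\ref{lem:elem}$(i)$,
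$$\lambda'' \Delta \leq \mu(\lambda'') - \mu(\lambda') \leq 4 \Delta (2 \Delta)^{p - 1}.$$
Hence $\Delta$ is bounded from below in terms of $\lambda''$. The bounded, nonincreasing function $e$ is therefore a step function, with finitely many jumps in each half-line $[\lambda'', + \infty)$.

We call $\lambda_1 > \lambda_2 > \ldots$ its jump points. We denote by $(e_0, \mu_0)$ the value of $(e, \mu)$ for large $\lambda$, and by $(e_k, \mu_k)$ its value just below $\lambda_k$. By continuity of $G_\infty$,
\begin{equation}
\label{kappa}
\kappa_k := G_\infty(\lambda_k) = \mu_{k - 1} - \lambda_k e_{k - 1} = \mu_k - \lambda_k e_k.
\end{equation}
In particular, $\mu_{k - 1} < \mu_k$. For $\lambda$ large, Lemma~\ref{lem:elem}$(i)$ shows that the maximum is attained at the left end of $I(t)$, so that $(e_0, \mu_0) = (e_L, \mu_L)$. Since $\mu_R \geq \mu(\lambda) \geq G_\infty(\lambda) \geq \mu_R - \lambda e_R$, we also have $\sup_k \mu_k = \mu_R$.

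The function $\boE(t, \cdot)$ is strictly increasing on $\overline{I(t)}$. We define the continuous curve $X_k$ by $\boE(t, X_k(t)) = e_k$. The energy between $X_k(t)$ and the corresponding point $x_\lambda(t)$ in \eqref{vertex} tends to $0$, so that \eqref{gap} follows from Lemma~\ref{lem:elem}$(i)$. Finally, Proposition~\ref{prop:mono} gives
$$\boM - \lambda_k \boE_+ \leq \kappa_k \quad {\rm on} \ \overline{I(t)},$$
which is the first half of \eqref{tube}.

\subsection{End of the proof of Proposition \ref{prop:tube}}

We fix $k \geq 1$ and set
$$H(t, \lambda) := \min_{x \in J_k(t)} (\boM - \lambda \boE_-)(t, x).$$
It remains to prove that $\liminf_{t \to + \infty} H(t, \lambda_k) \geq \kappa_k$. We argue by contradiction, and assume that $H(t_n, \lambda_k) < \kappa_k - 4 \eps$ for some $\eps > 0$ and some sequence $t_n \to + \infty$.

\medskip
\noindent{\it Step 1. The deficit persists.}
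Let $|\lambda - \lambda_k| < \min \{ \eps/E, \lambda_k/2 \}$, so that $H(t_n, \lambda) < \kappa_k - 3 \eps$. By \eqref{gap} and \eqref{kappa}, there is a time $T$, independent of $\lambda$, after which
$$\boM - \lambda \boE_- \geq \kappa_k - 2 \eps \quad {\rm and} \quad \lambda w \leq \eps \quad \mbox{at both ends of } J_k(t).$$
Suppose that $t \geq T + 1$ and $H(t, \lambda) \leq \kappa_k - 3 \eps$, and let $Y(t)$ be a point where the minimum is attained. It is interior to $J_k(t)$, and
\begin{equation}
\label{right}
\int_{Y(t)}^x \Big( m - \lambda \Big( \partial_x \psi - \frac{\psi}{2} \Big)^2 \Big) \geq 0 \quad {\rm for \ all} \ x \in [Y(t), X_k(t)].
\end{equation}
For $x = X_k(t)$, this integral is at least $\eps \geq \lambda w(t, X_k(t))$. Applying Lemma~\ref{lem:key} to $\psi(t, - \cdot)$, we obtain $\lambda w \leq (p + 1) \beta$ at $Y(t)$.

We follow the characteristic through $(t, Y(t))$ backward in time. Since $\boM - \lambda \boE_-$ varies at a bounded rate along it, it does not reach the ends of $J_k$ before a fixed time $h_0 \in (0, 1)$ has elapsed. By \eqref{mono-},
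$$H(t - h, \lambda) \leq H(t, \lambda) - \frac{\lambda h}{2 (p + 1)}\, w(t, Y(t))^{p + 1} + C h^2 \quad {\rm for} \ 0 < h \leq h_0.$$
We iterate this inequality backward from the times $t_n$, with steps tending to $0$. It follows that $H(\cdot, \lambda)$ is nondecreasing and less than $\kappa_k - 3 \eps$ on $[T + 1, + \infty)$. As in Proposition~\ref{prop:mono}, $w(t, Y(t)) \to 0$.

The limit of $H(t, \lambda)$ is concave in $\lambda$. We fix a value of $\lambda$ at which it is differentiable. As in \eqref{vertex}, we obtain
\begin{equation}
\label{star}
(\boE, \boM, w)(t, Y(t)) \to (e_*, \mu_*, 0), \quad {\rm with} \quad \mu_* \leq \kappa_k + \lambda_k e_* - 2 \eps.
\end{equation}
If $e_*$ were equal to $e_{k - 1}$ or $e_k$, Lemma~\ref{lem:elem}$(i)$ would give $\mu_* = \mu_{k - 1}$ or $\mu_* = \mu_k$, respectively. This is excluded by \eqref{kappa} and \eqref{star}. Hence $e_{k - 1} < e_* < e_k$, and $\mu_* < \mu_k$.

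By \eqref{right} and Lemma~\ref{lem:elem}$(ii)$, $w \to 0$ uniformly on $[Y, X_k] \cap [Y, Y + R]$, for any $R > 0$. The momentum in $[Y, X_k]$ tends to $\mu_k - \mu_* > 0$, so that $X_k - Y \to + \infty$. Consequently,
\begin{equation}
\label{betaY}
\beta(t, Y(t)) \to 0.
\end{equation}

\medskip
\noindent{\it Step 2. A virial argument.}
For $\eta > 0$ small, we set
$$\hat{e}_1 := e_{k - 1} + 2 \eta < \hat{e}_2 := e_* - 2 \eta < \hat{e}_3 := e_k - 2 \eta,$$
and define $\theta \in (0, 1)$ by $\hat{e}_2 = \theta \hat{e}_1 + (1 - \theta) \hat{e}_3$. Mollifying a tent function, we obtain a smooth function $\Phi \geq 0$, with compact support in $(e_{k - 1}, e_k)$, such that
$$\Phi'' = \theta \chi_1 - \chi_2 + (1 - \theta) \chi_3,$$
where $\chi_i$ is a probability density supported in $[\hat{e}_i - \eta, \hat{e}_i + \eta]$. Consider the quantity
$$V(t) := 2 \int_{I(t)} \Phi(\boE_+(t, x)) \, \frac{dx}{w(t, x)} = 2 \int_I \Phi \big( \boE_+(t, q(t, y)) \big) \, \frac{dy}{w(0, y)} \geq 0,$$
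where we have used \eqref{lag}. The last integrand has compact support in $I$, locally uniformly in time. By \eqref{Pi}, $V$ is of class $\boC^1$ and
$$V'(t) = \int_{I(t)} \Phi'(\boE_+) \, \partial_x \Pi = - \int_{I(t)} \Phi''(\boE_+) \, \Pi \, \partial_x \boE_+.$$
Each function $\chi_i(\boE_+)\, \partial_x \boE_+$ is a probability density on $I(t)$. For $t$ large, we estimate $\Pi$ on its support.

For $i = 1$, the support lies to the right of $X_{k - 1}(t)$, and $\Pi \geq \frac{p}{p + 1} \mu_{k - 1} - o(1)$ there. For $i = 2$, it lies to the left of $Y(t)$. Lemma~\ref{lem:elem}$(iii)$, \eqref{star} and \eqref{betaY} give $\Pi \leq \frac{p}{p + 1} \mu_* + C \eta^{1/2} + o(1)$. For $i = 3$, it lies to the left of $X_k(t)$, and Lemma~\ref{lem:elem}$(iii)$ gives $\Pi \geq \frac{p}{p + 1} \mu_k - C \eta^{1/2} - o(1)$. Therefore
$$\limsup_{t \to + \infty} V'(t) \leq \frac{p}{p + 1} \big( \mu_* - \theta \mu_{k - 1} - (1 - \theta) \mu_k \big) + C \eta^{1/2}.$$
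By \eqref{kappa}, $\theta \mu_{k - 1} + (1 - \theta) \mu_k \to \kappa_k + \lambda_k e_*$ as $\eta \to 0$. In view of \eqref{star}, the right-hand side is negative for $\eta$ small. Then $V(t) \to - \infty$, whereas $V \geq 0$. This contradiction completes the proof of Proposition~\ref{prop:tube}. \qed

\subsection{Proof of Lemma \ref{lem:key}}
\label{sub:key}

Multiplying $\psi$ by a constant, we may assume that $\lambda = 1$. We use the variable $\tau := x_0 - x$, and a prime denotes the derivative with respect to $\tau$. Setting $\phi(\tau) := \psi(x_0 - \tau)$ and $\zeta := \phi/2 - \phi'$, we have $\boB' = \phi^{2p} - \zeta^2$, and $\boB$ vanishes at $\tau = 0$. We may assume that $\phi(0) > 0$.

Let $\gamma := 1/(p + 1) \leq 1/6$. Where $\phi > 0$, we define
$$N := \gamma \big( \phi^2 + \min \{ \phi, 1 \}^{p + 1} \big), \qquad \ell := \frac{1}{2} + \gamma \min \{ \phi, 1 \}^{1 - p}, \qquad Z := N - \ell \boB.$$
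We claim that
\begin{equation}
\label{calib}
\Gamma := \phi^{2p} + Z' - Z \geq 0 \quad \mbox{almost everywhere on } \{ \phi > 0, \ Z > 0 \}.
\end{equation}

On the set $\{ \phi \geq 1 \}$, we have $\ell' = 0$ and $N' = 2 \gamma \phi \phi'$ almost everywhere. Since $\ell \geq 1/2$ and $\boB \geq 0$,
$$\Gamma = \Big( \frac{1}{2} - \gamma \Big) \phi^{2p} + \ell \zeta^2 - 2 \gamma \phi \zeta - \gamma + \ell \boB \geq \Big( \frac{1}{2} - 2 \gamma - 2 \gamma^2 \Big) \phi^2 \geq 0.$$

On the set $\{ 0 < \phi < 1 \}$, we write $l := \gamma \phi^{1 - p} \geq \gamma$, $\boB = \sigma \phi^{p + 1}$ and $\xi := \zeta - \phi^p$. Then $\ell = l + 1/2$ and $N = (l + \gamma) \phi^{p + 1}$, so that the condition $Z > 0$ gives
$$0 \leq \sigma < \frac{l + \gamma}{l + 1/2} < 1.$$
Using $N' = 2 \ell \phi^p \phi'$ and $\ell' = - (p - 1)\, l \phi'/\phi$, we compute
$$\Gamma = \ell \xi^2 - (p - 1) \sigma l \phi^p \xi + \phi^{p + 1} \Big( \frac{p - 5}{2} \gamma + \sigma \Big( \frac{p + 1}{2}\, l - \frac{p - 3}{2} \gamma \Big) \Big).$$
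The sum of the first two terms is at least $- (p - 1)^2 \sigma^2 \gamma\, l \phi^{p + 1}/(4 \ell)$. Moreover,
$$\frac{\sigma}{\ell} \leq \frac{l + \gamma}{(l + 1/2)^2} \leq \frac{1}{4 (1/2 - \gamma)} = \frac{1}{2 (p - 1) \gamma}.$$
Since $l \geq \gamma$, we obtain
$$\frac{\Gamma}{\phi^{p + 1}} \geq \frac{p - 5}{2} \gamma + \sigma \Big( \frac{3 p + 5}{8}\, l - \frac{p - 3}{2} \gamma \Big) \geq \gamma \Big( \frac{p - 5}{2} + \sigma\, \frac{17 - p}{8} \Big).$$
The last expression is affine in $\sigma$, and nonnegative for $\sigma = 0$ and $\sigma = 1$. This proves \eqref{calib}.

Let $[0, \tau_1)$ be the maximal subinterval of $[0, x_0 - x_1)$ on which $\phi$ and $Z$ are positive. We check that $Z \to 0$ at $\tau_1$. If $\phi \to 0$ there, which is the case when $\tau_1 = + \infty$, this follows from $Z \leq N$. Otherwise, $Z$ is continuous at $\tau_1$. It then vanishes there, either by maximality, or because $\tau_1 = x_0 - x_1$ and $N \leq \ell \phi^2 \leq \ell \boB$ at this point.

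Multiplying \eqref{calib} by $e^{- \tau}$ and integrating over $(0, \tau_1)$, we conclude that
$$\gamma \phi(0)^2 \leq Z(0) \leq \int_0^{\tau_1} e^{- \tau} \phi(\tau)^{2p} \, d\tau,$$
which gives the inequality of the lemma. \qed

\end{document}
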